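\documentclass[11pt]{amsart}
\usepackage{latexsym, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{nrmk}[thm]{Remark}
\newtheorem{fact}[thm]{Fact}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ld}{\backslash}
\newcommand{\sm}{\smallsetminus}
\numberwithin{equation}{section}

\begin{document}

\title[Local loops with dilations]{Local loops with dilations and the dimension of Busemann $G$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a locally compact local loop is finite-dimensional near its
identity if it can be shrunk to that point by a continuous family of open
embeddings. No associativity is assumed, and the embeddings need not respect
the product. It follows that every Busemann $G$-space is finite-dimensional,
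which answers a question of Busemann, and that every compact connected
projective plane has dimension $2$, $4$, $8$ or $16$. The proof rests on a
finiteness theorem for families of maps with pairwise disjoint zero sets.
\end{abstract}
\maketitle

\section{Introduction}

\noindent
All spaces in this paper are metrizable, all maps are continuous, and $\dim$
is covering dimension. A \emph{local loop} is a space $X$ with a point $e$ and
two maps $(x,y)\mapsto xy$ and $(x,y)\mapsto x\ld y$ from a neighborhood of
$(e,e)$ into $X$, such that
$$xe=ex=x,\qquad x(x\ld y)=y=x\ld (xy)$$
for all $x,y$ near $e$. We do not ask for a right division. A \emph{dilation}
of $X$ is a map $(t,x)\mapsto \delta_t(x)\colon [0,1]\times D\to X$, where $D$
is an open neighborhood of $e$, such that
$$\delta_1(x)=x,\qquad \delta_0(x)=e,\qquad \delta_t(e)=e,$$
and such that $(t,x)\mapsto (t,\delta_t(x))$ is an open embedding of
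$(0,1]\times D$ into $(0,1]\times X$. No relation between $\delta$ and the
product is required.

Van den Dries and Goldbring \cite{DG}, building on Siebert \cite{Si}, proved
that a locally compact, locally connected local group with a contractive
pseudo-automorphism is locally a Lie group. In particular it is
finite-dimensional near the identity. Several geometries that are defined
without coordinates carry a local product and a contraction, but their product
is not associative, and their contraction does not preserve it. We prove that
finite-dimensionality survives the loss of both properties, provided the
contraction comes in a continuous family.

\begin{thm}\label{T:main}
If $X$ is a locally compact local loop with a dilation, then some neighborhood
of $e$ is finite-dimensional.
\end{thm}

\noindent
Our main application concerns Busemann's axioms for the geometry of geodesics
\cite{Bu}. A \emph{$G$-space} is a metric space $(X,\rho)$ in which closed
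bounded sets are compact, any two points are joined by a segment, and segments
can be prolonged locally and uniquely. The last condition has two parts. Every
point has a neighborhood such that for any two distinct points $x,y$ in it there
is $z\ne y$ with $\rho(x,y)+\rho(y,z)=\rho(x,z)$. Moreover, for any $x\neq y$, a
solution $z$ of this equation is determined by $\rho(y,z)$. Busemann asked
whether these axioms force the dimension to be finite, and he conjectured that
finite-dimensional $G$-spaces are manifolds; see the survey \cite{HR}.

\begin{thm}\label{T:G}
Every $G$-space is finite-dimensional.
\end{thm}

\noindent
Berestovski\u{\i} \cite{Be} proved this when small balls are convex, and
Berestovski\u{\i}, Halverson and Repov\v{s} \cite{BHR} proved it for locally
$G$-homogeneous spaces. By Theorem~\ref{T:G} and a theorem of
Thurston \cite{Th}, every $G$-space is a Euclidean neighborhood retract and a
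homology manifold.

The same question arises in topological geometry. L\"owen \cite{Lo} determined
the possible dimensions of compact connected projective planes under the
assumption that the dimension is finite, and much of the theory in \cite{CPP}
carries this assumption. It can be dropped.

\begin{thm}\label{T:planes}
Every compact connected topological projective plane is finite-dimensional.
Hence its point space has dimension $2$, $4$, $8$ or $16$.
\end{thm}

\noindent
As far as we know, both questions were open. We do not prove that the spaces in
these theorems are manifolds.

\medskip\noindent
The associative case rests on the structure theory of locally compact groups,
and our argument is of a different kind. In Section 2 we prove that a compact
space is finite-dimensional if it parametrizes homologically nontrivial maps
from a polyhedron to $\R^n$ with pairwise disjoint zero sets. In Section 3 we
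show that the local homology of $X$ at $e$ is nonzero. In general this step
uses a fixed point theorem of Cauty \cite{Ca}; for $G$-spaces we also give an
elementary proof. In Section 4 we use a local homology class and the division of
$X$ to produce a family to which Section 2 applies, and we derive the three
theorems.

\medskip\noindent
We fix some notation. Homology and cohomology are singular with rational
coefficients unless we say otherwise. For a locally compact separable space $V$
we let $V^+=V\cup\{\infty\}$ be its one-point compactification, so
$S^N=(\R^N)^+$. For a map $\Phi$ on a product $K\times P$ we write
$\Phi_x=\Phi(x,\cdot)$. The \emph{zero set} of a map into $\R^N$ or $S^N$ is the
preimage of $0$. From dimension theory we use the sum theorem and the fact that
a compact space $K$ has $\dim K\le m$ if and only if every map from a closed
subset of $K$ to $S^m$ extends to $K$; see \cite{HW}.

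\section{Maps with disjoint zero sets}

\noindent
In this section $K$ is a nonempty compact space. No loops are involved.

\begin{thm}\label{T:zero}
Let $(P,P_0)$ be a pair of compact polyhedra, let $n\ge 1$, and let
$\Phi\colon K\times P\to \R^n$ be a map such that:
\begin{enumerate}
\item no $\Phi_x$ has a zero in $P_0$;
\item the zero sets of the maps $\Phi_x$, $x\in K$, are pairwise disjoint;
\item each $\Phi_x$ induces a nonzero map
$H_n(P,P_0)\to H_n(\R^n,\R^n\sm\{0\})$.
\end{enumerate}
Then $K$ is finite-dimensional.
\end{thm}

\noindent
The hypotheses make $K$ an image of a closed subset of $P$, but that is true of
every compact space. Nor would a bound on cohomological dimension be enough,
because of Dranishnikov's examples \cite{Dr}. We shall first replace $\Phi$ by a
family of degree one, at the price of a larger domain, and then bound $\dim K$
directly.

Let $\xi$ be a continuous vector field with compact zero set on a smooth
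manifold without boundary. Its \emph{index} is the signed number of zeros of a
small perturbation with nondegenerate zeros \cite{Mi}. On an open subset of
$\R^N$ this is the Brouwer degree. The index is additive when the zero set is
split into disjoint compact pieces, and it is invariant under homotopies whose
zeros stay in a compact set. It is multiplicative for products, and it is
multiplied by $k$ when the field is lifted to a $k$-sheeted cover.

A \textbf{separating family of index $d$} on a smooth manifold $W$ is a family
$(\xi_x)_{x\in K}$ of vector fields on $W$, jointly continuous on $K\times W$,
such that the zero sets are pairwise disjoint and lie in one compact subset of
$W$, and each $\xi_x$ has index $d$. Let $I(K)$ be the set of all $d\in\Z$ for
which there is such a family on some manifold.

The set $I(K)$ is a subgroup of $\Z$. Indeed, a nowhere vanishing field gives
$0\in I(K)$. Taking the product with the field $t\mapsto \pm t$ on $\R$ raises
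the dimension of $W$ by one and multiplies the index by $\pm1$. Finally, indices
add under disjoint union of manifolds of the same dimension.

\begin{lemma}\label{L:forms}
For $d\in\Z$ the following are equivalent:
\begin{enumerate}
\item $d\in I(K)$;
\item for some $N\ge1$ there is a map $\Psi\colon K\times S^N\to S^N$ such that
the maps $\Psi_x$ fix $\infty$, have degree $d$, and have pairwise disjoint zero
sets;
\item for some $N\ge 2$ there is a separating family of index $d$ on $\R^N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(\xi_x)$ be a separating family of index $d$ on $W$. Embed $W$ in some
$\R^N$, and let $r\colon T\to W$ be the normal projection of a tubular
neighborhood. As in \cite[\S6]{Mi}, the field
$$\eta_x(y):=\xi_x(r(y))+(y-r(y))\qquad (y\in T)$$
has the same zeros and the same index as $\xi_x$. Take an open set $T_0$ that
contains all these zeros and has compact closure in $T$. There is
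$\varepsilon>0$ with $|\eta_x|\ge\varepsilon$ on $\partial T_0$ for all $x$. Let
$\kappa\colon\R^N\to S^N$ expand the open $\varepsilon$-ball radially onto
$\R^N$ and send its complement to $\infty$. Put $\Psi_x:=\kappa\circ\eta_x$ on
$T_0$ and $\Psi_x:=\infty$ elsewhere. This gives (2).

Assume (2). Identify the target with the unit sphere of $\R^{N+1}$ so that
$\infty$ and $0$ become antipodal points $b$ and $-b$. View $\Psi_x$ as a map on
$[0,1]^N$ that sends the boundary to $b$, and put
$$\xi_x(t,s):=(1-s)\Psi_x(t)+sb\qquad \big((t,s)\in[0,1]^N\times[0,1]\big).$$
This vanishes exactly when $s=1/2$ and $\Psi_x(t)=-b$. On the boundary of the
cube $[0,1]^{N+1}$ it equals $\Psi_x$ on the face $s=0$ and equals $b$
elsewhere, so its degree is $\pm d$. Extend it to $\R^{N+1}$ by composing with
the nearest point retraction onto the cube, and correct the sign by a reflection
of the target if necessary. This gives (3). Clearly (3) implies (1).
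\end{proof}

\noindent
The next lemma is the main step. If each $\xi_x$ had exactly $d$ zeros, all
positive, we would pass to the nonconstant $p$-tuples of zeros modulo cyclic
permutation. The proof carries this out for arbitrary zero sets. The operation
$d\mapsto (d^p-d)/p$ is familiar from Burnside rings and $\delta$-rings. The fact
that it lowers the $p$-adic valuation is used in a similar way in the proof of
May's nilpotence conjecture in \cite{MNN}.

\begin{lemma}\label{L:delta}
If $d\in I(K)$ and $p$ is a prime, then $(d^p-d)/p\in I(K)$. Consequently
$I(K)=\{0\}$ or $I(K)=\Z$.
\end{lemma}

\begin{proof}
Take a separating family $(\xi_x)$ of index $d$ on $\R^N$. The cyclic group $C$
of order $p$ acts on $(\R^N)^p$ by permuting the factors. The field
$$F_x(t_1,\dots,t_p):=(\xi_x(t_1),\dots,\xi_x(t_p))$$
is $C$-invariant and has index $d^p$. Write $(\R^N)^p=\Delta\oplus E$, where
$\Delta$ is the diagonal and $E$ is its orthogonal complement. Then
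$F_x(\Delta)\subseteq\Delta$, and $C$ acts freely off $\Delta$ because $p$ is
prime. For $v\in E$ put
$$\pi(v):=\begin{cases} 0&\text{if }|v|\le1,\\
v-v/|v|&\text{if }|v|\ge 1,\end{cases}
\qquad \chi(v):=\max(1-|v|,0).$$
Define a $C$-invariant field $\eta_x$ by
$$\eta_x(a+v):=F_x(a+\pi(v))+\chi(v)v\qquad(a\in\Delta,\ v\in E).$$
If $|v|\ge1$, the second term vanishes. If $|v|\le 1$, the first term lies in
$\Delta$ and the second lies in $E$. So in all cases
\begin{equation}\label{E:zeros}
\eta_x(a+v)=0\quad\Longleftrightarrow\quad F_x(a+\pi(v))=0\ \text{ and }\
\chi(v)v=0.
\end{equation}
It follows that the zero sets of the $\eta_x$ are pairwise disjoint and
uniformly bounded, and that each zero has $v=0$ or $|v|\geq 1$.

The field $\eta_x$ has index $d^p$. To see this, first multiply the term
$\chi(v)v$ by a scalar that decreases from $1$ to $0$, and then deform $\pi(v)$
linearly to $v$. During the first homotopy every zero satisfies
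$F_x(a+\pi(v))=0$. During the second, the vector that replaces $\pi(v)$ has
length at least $|v|-1$. So the zeros stay bounded, and we end with $F_x$.

On the open set $\{|v|<1\}$ the field $\eta_x$ is the product of
$F_x|\Delta$, which is a copy of $\xi_x$, and the field $v\mapsto\chi(v)v$,
which has index $1$. Thus the zeros with $v=0$ contribute $d$. The remaining
zeros lie in a compact subset of $\widetilde W:=\{|v|>1/2\}$, and they
contribute $d^p-d$. As $C$ acts freely on $\widetilde W$, the fields $\eta_x$
descend to the manifold $\widetilde W/C$. There they form a separating family of
index $(d^p-d)/p$.

For the last assertion, suppose $I(K)=d\Z$ with $d>1$, and let $p$ be a prime
factor of $d$. Then $(d^p-d)/p=(d/p)(d^{p-1}-1)$ has smaller $p$-adic valuation
than $d$, so it does not lie in $d\Z$. This is a contradiction.
\end{proof}

\begin{lemma}\label{L:one}
If $1\in I(K)$, then $K$ is finite-dimensional.
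\end{lemma}

\begin{proof}
Take a separating family $(\xi_x)$ of index $1$ on $\R^N$, $N\ge2$, and a closed
ball $B$ about $0$ whose interior contains all the zeros. Let $x_0\in K$. By
Hopf's theorem, $\xi_{x_0}|B$ is homotopic to the inclusion through maps without
zeros on $\partial B$. For $x$ near $x_0$, the linear homotopy from
$\xi_{x_0}$ to $\xi_x$ also has no zeros on $\partial B$. So there are a closed
neighborhood $K_0$ of $x_0$ and a map $H\colon K_0\times B\times[0,1]\to\R^N$
with
$$H(x,t,0)=t,\qquad H(x,t,1)=\xi_x(t),\qquad
H(x,t,s)\ne0\ \text{ for }t\in\partial B.$$
By the sum theorem it is enough to show that $\dim K_0\le 2N$.

Let $B'$ be the closed unit ball of $\R^{N+1}$. The boundary $\Sigma$ of
$B\times B'$ is a $2N$-sphere and a retract of $\R^{2N+1}\sm\{0\}$. Let
$A\subseteq K_0$ be closed and let $f\colon A\to\Sigma$ be a map. We must extend
$f$ to $K_0$. First extend it to a map $(g,g')\colon K_0\to B\times B'$, and put
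$$Y:=\{x\in K_0:\ \xi_x(g(x))=0\}.$$
Since the zero sets are pairwise disjoint, $g$ is injective on the compact set
$Y$. Hence $\dim Y\le N$. For $x\in Y\cap A$ we have $g(x)\notin\partial B$, so
$g'(x)\in\partial B'=S^N$. Therefore $g'|(Y\cap A)$ extends to a map
$Y\to\partial B'$. Combining this extension with $g'|A$ and applying Tietze's
theorem, we get $h\colon K_0\to\R^{N+1}$ that agrees with $g'$ on $A$ and has no
zero on $Y$. Then
$$x\mapsto\big(\xi_x(g(x)),\,h(x)\big)$$
has no zero on $K_0$. Its restriction to $A$ is joined to $f$ by the homotopy
$\big(H(x,g(x),s),\,g'(x)\big)$. This homotopy avoids $0$, because each
$x\in A$ has $g(x)\in\partial B$ or $g'(x)\in\partial B'$. By Borsuk's homotopy
extension theorem, $f$ extends to a map $K_0\to\R^{2N+1}\sm\{0\}$, and thus to a
map $K_0\to\Sigma$.
\end{proof}

\medskip\noindent
\textbf{Proof of Theorem~\ref{T:zero}.} By the sum theorem we may replace $K$ by
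a small closed neighborhood of any of its points. So we may assume that the maps
$\Phi_x\colon(P,P_0)\to(\R^n,\R^n\sm\{0\})$ are all homotopic. Take
$\varepsilon>0$ with $|\Phi|\ge\varepsilon$ on $K\times P_0$, and compose with
the map $\kappa$ from the proof of Lemma~\ref{L:forms}. We obtain based maps
$\bar\Phi_x\colon P/P_0\to S^n$ with the same zero sets, all inducing the same
nonzero map on $H_n$. (If $P_0$ is empty, $P/P_0$ means $P$ with a disjoint base
point.)

Let $j\ge n+2$. The complex $L:=(P/P_0)\wedge S^j$ is $(j-1)$-connected and
$n+j\le 2j-2$. By Serre's rational Hurewicz theorem \cite{Se}, the space
$H_{n+j}(L)$ is spanned by spherical classes. So there is a based map
$\sigma\colon S^{n+j}\to L$ such that the maps
$$\Psi_x:=(\bar\Phi_x\wedge\mathrm{id})\circ\sigma\colon\ S^{n+j}\to S^{n+j}$$
have a common nonzero degree. The zero set of $\Psi_x$ is
$\sigma^{-1}(\Phi_x^{-1}(0)\times\{0\})$, so these zero sets are pairwise
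disjoint. By Lemma~\ref{L:forms}, $I(K)\ne\{0\}$. Now apply
Lemmas~\ref{L:delta} and~\ref{L:one}. \qed

\section{Local homology}

\noindent
In this section $X$ is a locally compact local loop, and $\delta$ is a dilation
of $X$ with domain $[0,1]\times D$.

For $x,y$ near $e$ we have $e\ld y=y$, and $x\ld y=e$ holds if and only if
$x=y$. If $U$ is a small open neighborhood of $e$, then
$(x,y)\mapsto(x,x\ld y)$ is an open embedding of $U\times U$ into $U\times X$,
with inverse $(x,z)\mapsto(x,xz)$. The map
$$\lambda(x,y,t):=x\,\delta_t(x\ld y)$$
satisfies $\lambda(x,y,0)=x$, $\lambda(x,y,1)=y$ and $\lambda(x,x,t)=x$. A space
that has such a map, defined for $(x,y)$ in a neighborhood of the diagonal and
$t\in[0,1]$, is called \emph{locally equiconnected}. This property passes to open
subsets and finite products, and it implies local contractibility. Thus all
sufficiently small open neighborhoods of $e$ are locally equiconnected.

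The following map will be used twice. It takes the place of the radial
projection of a punctured cone onto its base.

\begin{lemma}\label{L:w}
Let $V$ be an open neighborhood of $e$ whose closure is a compact subset of $D$.
Define $w\colon (X\times\R)\sm\{(e,0)\}\to V^+$ by
$$w(y,s):=x\quad\text{if } s>0,\ x\in V \text{ and } y=\delta_{\min(s,1)}(x),$$
and $w(y,s):=\infty$ at all other points. Then $w$ is continuous.
\end{lemma}

\begin{proof}
The preimage of an open subset of $V$ is open, by the definition of a dilation.
The preimage of a compact set $C\subseteq V$ is
$\{(\delta_{\min(s,1)}(x),s):\ s>0,\ x\in C\}$. The closure of this set in
$X\times\R$ contains at most one further point, namely $(e,0)$.
\end{proof}

\noindent
We need the case of Lefschetz number $1$ of Cauty's Lefschetz--Hopf theorem.

\begin{fact}[\cite{Ca}]\label{F:Cauty}
Let $O$ be a nonempty locally equiconnected metrizable space, and let
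$F\colon O\to O$ be a map whose image lies in a compact subset of $O$. If $F$
induces the zero map on reduced rational homology, then $F$ has a fixed point.
\end{fact}

\begin{prop}\label{P:nonzero}
We have $H_n(X,X\sm\{e\})\ne0$ for some $n$.
\end{prop}

\begin{proof}
We shall construct an analogue of the antipodal map near $(e,0)$ in
$X\times\R$. Choose open neighborhoods $U_2,U_1,U,V$ of $e$, in this order, such
that:
\begin{itemize}
\item $U_2$ is locally equiconnected;
\item $U_1\subseteq D$ and $\delta([0,1]\times U_1)\subseteq U_2$;
\item $\overline U$ is compact, $x\ld y\in D$ for all $x,y\in\overline U$, the
remarks at the start of this section apply to $\overline U$, and
$\delta([0,1]\times\overline U)\subseteq U_1$;
\item $\overline V\subseteq U$, and the compact set
$V^*:=\delta([0,1]\times\overline V)$ is contained in $U$.
\end{itemize}
Put $O:=(U_2\times\R)\sm\{(e,0)\}$, and let $w\colon O\to V^+$ be as in
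Lemma~\ref{L:w}. Let $c\colon U^+\to V^+$ be the identity on $V$ and send all
other points to $\infty$.

\medskip\noindent
\textbf{Claim 1:} There is a map $j\colon U^+\to O$ with image in $U_1\times\R$
such that $w\circ j=c$.

\medskip\noindent
Take $\theta\colon U^+\to[0,2]$ equal to $0$ on $V^*$ and equal to $2$ near
$\infty$. Put $j(\infty):=(e,-1)$, and for $y\in U$ put
$$j(y):=\begin{cases}(y,\,1-2\theta(y))&\text{if }\theta(y)\le1,\\
(\delta_{2-\theta(y)}(y),\,-1)&\text{if }\theta(y)\ge1.\end{cases}$$
This map is continuous, and it avoids $(e,0)$ because $\theta(e)=0$. If
$y\in V^*$, then $j(y)=(y,1)$, so $w(j(y))=c(y)$. If $y\notin V^*$, then
$w(j(y))=\infty=c(y)$, since either the second coordinate of $j(y)$ is $-1$ or
the first lies in no set $\delta_s(V)$.

\medskip\noindent
\textbf{Claim 2:} There is a map $\varphi\colon V^+\to U^+$ such that
$c\circ\varphi$ has no fixed point.

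\medskip\noindent
Take $\tau\colon V^+\to[0,1]$ equal to $0$ near $e$ and equal to $1$ near
$\infty$. For $x\in V$ with $\tau(x)>0$ consider the equation
\begin{equation}\label{E:phi}
\delta_{\tau(x)}(x\ld y)=x\ld e\qquad (y\in U).
\end{equation}
It has at most one solution. Let $\varphi(x)$ be this solution if it exists, and
put $\varphi(x):=\infty$ for all other $x\in V$. Finally, put
$\varphi(\infty):=e$. Where $\tau=1$ we have $\varphi=e$, so $\varphi$ is
continuous at $\infty$.

To check continuity on $V$, note that
$(x,y)\mapsto(x,\delta_{\tau(x)}(x\ld y))$ is an open embedding of
$\{x\in V:\tau(x)>0\}\times U$ into $V\times X$. So the preimage in $V$ of an
open subset of $U$ is open. Let $C\subseteq U$ be compact, and let $Z$ be the set
of all $x\in V$ for which \eqref{E:phi} holds for some $y\in C$, now allowing
$\tau(x)=0$. Then $Z$ is closed in $V$. If $x\in Z$ and $\tau(x)=0$, then
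$x\ld e=e$, so $x=e$. As $\tau$ vanishes near $e$, this point is isolated in
$Z$. Hence $V\cap\varphi^{-1}(C)=Z\sm\{e\}$ is closed in $V$, and $\varphi$ is
continuous.

We have $c(\varphi(\infty))=e\neq\infty$. If $x\in V$ and $c(\varphi(x))=x$,
then $\tau(x)>0$ and $y=x$ solves \eqref{E:phi}. This gives $x\ld e=e$, so $x=e$
and $\tau(x)=0$, a contradiction. Claim 2 follows.

\medskip\noindent
Put $F:=j\circ\varphi\circ w\colon O\to O$. Its image lies in the compact set
$j(U^+)$. It has no fixed point, since $w\circ F=(c\circ\varphi)\circ w$.

Suppose that $H_*(X,X\sm\{e\})=0$. By excision and the K\"unneth theorem, the
inclusion $O\to U_2\times\R$ is then an isomorphism on homology. The composite of
$F$ with this inclusion is null-homotopic, since it factors through
$U_1\times\R$ and $\delta$ contracts $U_1$ in $U_2$. So $F$ is zero on reduced
homology. This contradicts Fact~\ref{F:Cauty}.
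\end{proof}

\noindent
The rest of this section gives a second proof of Proposition~\ref{P:nonzero}
that covers $G$-spaces and avoids Fact~\ref{F:Cauty}. The first lemma is a
version of Atiyah's rotation trick \cite{At}.

\begin{lemma}\label{L:rank}
The vector space $\bigoplus_n H_n(X,X\sm\{e\};\F_2)$ has dimension at most one.
\end{lemma}

\begin{proof}
For $x,y$ near $e$ and $t\in[0,1]$ consider the three pairs
$$\big(x,\ \delta_t(x)\ld y\big),\qquad
\big(\lambda(x,y,t),\ x\ld y\big),\qquad
\big(y,\ x\ld\delta_{1-t}(y)\big).$$
Each equals $(e,e)$ only if $x=y=e$. Performed in succession, these homotopies
join $(x,y)\mapsto(x,y)$ to $(x,y)\mapsto(y,x\ld e)$. Let $\iota$ be the map on
local homology induced by $x\mapsto x\ld e$. By the K\"unneth theorem,
$a\otimes b=b\otimes\iota(a)$ for all local homology classes $a,b$ over $\F_2$.
If $a$ and $b$ are nonzero, this forces $a=b$.
\end{proof}

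\begin{lemma}\label{L:cone}
Suppose $e$ is the vertex of a neighborhood that is a cone over a nonempty
compact locally contractible space $S$, and that $S$ has an involution without
fixed points. Then $H_n(X,X\sm\{e\})\ne0$ for some $n$.
\end{lemma}

\begin{proof}
With any coefficients, $H_n(X,X\sm\{e\})\cong\widetilde H_{n-1}(S)$. Let $S'$ be
the quotient of $S$ by the involution, and let $\omega\in H^1(S';\F_2)$ be the
class of the double cover. By compactness, $S'$ is a finite union of open sets on
which $\omega$ vanishes, so $\omega$ is nilpotent. If $S$ were
$\F_2$-acyclic, the Gysin sequence would show that all powers of $\omega$ are
nonzero. So $\widetilde H_*(S;\F_2)\ne0$, and by Lemma~\ref{L:rank} this space
has dimension one.

Each integral homology group of $S$ is finitely generated, since $S$ is compact
and locally contractible \cite[\S II.17]{Br}. By the universal coefficient
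theorem, a finite cyclic summand of even order would contribute two dimensions
to $\widetilde H_*(S;\F_2)$, and one of odd order contributes none. So
$\widetilde H_*(S;\Z)$ has a summand $\Z$.
\end{proof}

\section{The dimension of local loops with a dilation}

\noindent
We use one more theorem of Serre. It plays a similar role in the recent proof of
the Hilbert--Smith conjecture \cite{OA}, on which nothing here depends.

\begin{fact}[\cite{Se}, Chapter V]\label{F:Serre}
Let $L$ be a compact polyhedron, let $n$ be odd, and let $\beta\in H^n(L)$. Then
some nonzero multiple of $\beta$ is the pullback of the fundamental class under a
map $L\to S^n$.
\end{fact}

\noindent
Every \v{C}ech class of a compact space is pulled back from a compact
polyhedron. So the same statement holds for rational \v{C}ech classes of compact
spaces.

\medskip\noindent
\textbf{Proof of Theorem~\ref{T:main}.} By Proposition~\ref{P:nonzero} we have
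$H_n(X,X\sm\{e\})\neq0$ for some $n$. The product $X\times\R$ is again a locally
compact local loop with a dilation, and its local homology is that of $X$ shifted
up by one degree. Replacing $X$ by $X\times\R$ if necessary, we may assume that
$n$ is odd.

Let $U\subseteq D$ be a locally equiconnected open neighborhood of $e$ such that
$x\ld y$ is defined for all $x,y\in U$ and equals $e$ only when $x=y$. We also
require $e\ld y=y$ on $U$. By excision there are a pair $(P,P_0)$ of compact
polyhedra, a map $z\colon(P,P_0)\to(U,U\sm\{e\})$, and classes
$a\in H_n(P,P_0)$ and $\alpha\in H^n(U,U\sm\{e\})$ with
$\langle\alpha,z_*a\rangle\ne0$. Choose an open neighborhood $V$ of $e$ with
compact closure in $U$, so small that
\begin{equation}\label{E:miss}
z(P_0)\cap\delta([0,1]\times\overline V)=\emptyset.
\end{equation}
Let $\bar z\colon(P,P_0)\to(V^+,\infty)$ be $z$ followed by the map that sends
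$U\sm V$ to $\infty$.

\medskip\noindent
\textbf{Claim:} There is a map $u\colon(V^+,\infty)\to(S^n,\infty)$ with
$(u\circ\bar z)_*a\ne0$.

\medskip\noindent
Since $U$ and $U\sm\{e\}$ are locally contractible, $\alpha$ comes from an
Alexander--Spanier class. Restrict that class to the closed pair $(U,U\sm V)$.
The Alexander--Spanier cohomology of this pair is the reduced \v{C}ech
cohomology of $V^+$; for these standard facts see \cite[Chapter 6]{Sp}. We obtain
a \v{C}ech class $\beta$ on $V^+$ with $\langle\bar z^*\beta,a\rangle\ne0$.
Apply Fact~\ref{F:Serre} to $\beta$, and follow the resulting map by a rotation
to make it preserve base points. This proves the claim.

\medskip\noindent
Identify $S^n$ with the unit sphere of $\R^{n+1}$. Let $\rho$ be a metric on $X$,
and let $w$ be the map of Lemma~\ref{L:w}. Define
$v\colon X\times\R\to\R^{n+1}$ by $v(e,0):=0$ and
$$v(y,s):=\big(\rho(y,e)+|s|\big)\,u(w(y,s))\qquad\text{for }(y,s)\ne(e,0).$$
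Then $v$ is continuous, and $(e,0)$ is its only zero. Put
$$P':=P\times[-1,1],\qquad
P_0':=(P_0\times[-1,1])\cup(P\times\{-1,1\}).$$
Let $K\subseteq U$ be a compact neighborhood of $e$ that is disjoint from
$z(P_0)$, and define $\Phi\colon K\times P'\to\R^{n+1}$ by
$$\Phi_x(t,s):=v\big(x\ld z(t),\,s\big).$$
The zero set of $\Phi_x$ is $z^{-1}(x)\times\{0\}$. These sets are pairwise
disjoint, and they miss $P_0'$. So conditions (1) and (2) of
Theorem~\ref{T:zero} hold.

For condition (3), first let $x=e$. On $P_0'$ we have
$\Phi_e/|\Phi_e|=u(w(z(t),s))$. This map equals $u\circ\bar z$ on $P\times\{1\}$.
It is constant on $P\times\{-1\}$, and by \eqref{E:miss} it has the same constant
value on $P_0\times[-1,1]$. Hence, under the isomorphism
$H_{n+1}(\R^{n+1},\R^{n+1}\sm\{0\})\cong H_n(S^n)$, the map $\Phi_e$ sends the
product of $a$ with the fundamental class of $[-1,1]$ to
$\pm(u\circ\bar z)_*a\ne0$. For $x$ near $e$, the map $\Phi_x$ is linearly
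homotopic to $\Phi_e$ without zeros on $P_0'$. So (3) holds after shrinking $K$.
By Theorem~\ref{T:zero}, $K$ is finite-dimensional. \qed

\begin{nrmk}
The division cannot be replaced by topological homogeneity. The Hilbert cube is
homogeneous and homeomorphic to its own cone, so it has a dilation at every
point.
\end{nrmk}

\noindent
We turn to $G$-spaces. Their basic local properties are as follows.

\begin{fact}[\cite{Bu}, Chapter I]\label{F:G}
Let $e$ be a point of a $G$-space $(X,\rho)$. For small $r>0$ the closed ball $B$
of radius $r$ about $e$ has the following properties. For all $x,y\in B$ there is
a unique map $\gamma_{xy}\colon[-1,2]\to X$ with
$$\gamma_{xy}(0)=x,\qquad\gamma_{xy}(1)=y,\qquad
\rho(\gamma_{xy}(s),\gamma_{xy}(t))=|s-t|\,\rho(x,y),$$
and $\gamma_{xy}(t)$ is continuous in $(x,y,t)$. Each point of $B\sm\{e\}$ lies
on exactly one segment of length $r$ that starts at $e$.
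\end{fact}

\medskip\noindent
\textbf{Proof of Theorem~\ref{T:G}.} We may assume that the $G$-space $X$ has
more than one point. Fix $e\in X$, and take $r$ and $B$ as in Fact~\ref{F:G}. The
segments from $e$ make $B$ a cone over the compact sphere of radius $r$. Hence
$\delta_t(y):=\gamma_{ey}(t)$ is a dilation on the open ball $D$ of radius $r$.

Let $\sigma_x(y):=\gamma_{xy}(-1)$ be the reflection in $x$, and let
$m(x):=\gamma_{ex}(1/2)$. For $x,y$ near $e$ we have
$\sigma_x(\sigma_x(y))=y$, and $\sigma_{m(x)}$ interchanges $e$ and $x$. So
$$xy:=\sigma_{m(x)}(\sigma_e(y)),\qquad x\ld y:=\sigma_e(\sigma_{m(x)}(y))$$
make $X$ a local loop. By Theorem~\ref{T:main}, $e$ has a finite-dimensional
neighborhood.

Let $d(e)$ be the least dimension of a neighborhood of $e$. For $x$ near $e$, the
reflection $\sigma_{m(x)}$ maps a neighborhood of $e$ homeomorphically onto a
neighborhood of $x$. So $d$ is a locally constant function on $X$. As $X$ is
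connected, $d$ is constant. As $X$ is separable, the sum theorem gives
$\dim X=d(e)<\infty$. \qed

\begin{nrmk}
Theorem~\ref{T:G} does not depend on Fact~\ref{F:Cauty}. The proof of
Theorem~\ref{T:main} uses that fact only to know that the local homology at $e$
is nonzero. In a $G$-space, let $S$ be the sphere of radius $r/2$ about $e$. It
is compact, and it is locally contractible because it is a retract of
$D\sm\{e\}$. The reflection $\sigma_e$ is an involution of $S$ without fixed
points. So Lemma~\ref{L:cone} applies.
\end{nrmk}

\noindent
For projective planes we use the standard description of their coordinates.

\begin{fact}[\cite{CPP}, \S\S41--42]\label{F:planes}
A coordinatizing ternary field $T$ of a compact connected projective plane is
locally compact, separable, metrizable and arcwise connected. Under addition it
is a topological loop with identity $0$. Multiplication is continuous, with
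$0x=x0=0$ and $1x=x$, and $(a,x)\mapsto(a,ax)$ is a homeomorphism of
$(T\sm\{0\})\times T$ onto itself. The point space of the plane is locally
homeomorphic to $T\times T$.
\end{fact}

\medskip\noindent
\textbf{Proof of Theorem~\ref{T:planes}.} Let $T$ be as in Fact~\ref{F:planes},
and take an arc $a\colon[0,1]\to T$ from $0$ to $1$. Then $\delta_t(x):=a(t)x$
is a dilation of the loop $(T,+)$; this is the contraction used in
\cite[\S42]{CPP}. By Theorem~\ref{T:main}, some neighborhood of $0$ is
finite-dimensional. Countably many translates of its interior cover $T$, so $T$
is finite-dimensional, and hence so is the point space. By L\"owen's theorem
\cite{Lo}, a compact connected projective plane of finite dimension has dimension
$2$, $4$, $8$ or $16$. \qed

\begin{thebibliography}{99}

\bibitem{At} M. F. Atiyah, \emph{Bott periodicity and the index of elliptic
operators}, Quart. J. Math. Oxford (2) \textbf{19} (1968), 113--140.

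\bibitem{Be} V. N. Berestovski\u{\i}, \emph{On the finite-dimensionality problem
for Busemann $G$-spaces}, Siberian Math. J. \textbf{18} (1977), 159--161.

\bibitem{BHR} V. N. Berestovski\u{\i}, D. M. Halverson and D. Repov\v{s},
\emph{Locally $G$-homogeneous Busemann $G$-spaces}, Differential Geom. Appl.
\textbf{29} (2011), 299--318.

\bibitem{Br} G. E. Bredon, \emph{Sheaf Theory}, 2nd ed., Springer, 1997.

\bibitem{Bu} H. Busemann, \emph{The Geometry of Geodesics}, Academic Press, 1955.

\bibitem{Ca} R. Cauty, \emph{R\'etractes absolus de voisinage alg\'ebriques},
Serdica Math. J. \textbf{31} (2005), 309--354.

\bibitem{Dr} A. N. Dranishnikov, \emph{On a problem of P. S. Aleksandrov}, Mat.
Sb. \textbf{135} (1988), 551--557.

\bibitem{DG} L. van den Dries and I. Goldbring, \emph{Locally compact contractive
local groups}, J. Lie Theory \textbf{19} (2009), 685--695.

\bibitem{HR} D. M. Halverson and D. Repov\v{s}, \emph{The Bing--Borsuk and the
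Busemann conjectures}, Math. Commun. \textbf{13} (2008), 163--184.

\bibitem{HW} W. Hurewicz and H. Wallman, \emph{Dimension Theory}, Princeton
University Press, 1941.

\bibitem{Lo} R. L\"owen, \emph{Topology and dimension of stable planes: on a
conjecture of H. Freudenthal}, J. Reine Angew. Math. \textbf{343} (1983),
108--122.

\bibitem{MNN} A. Mathew, N. Naumann and J. Noel, \emph{On a nilpotence conjecture
of J. P. May}, J. Topol. \textbf{8} (2015), 917--932.

\bibitem{Mi} J. Milnor, \emph{Topology from the Differentiable Viewpoint},
University Press of Virginia, 1965.

\bibitem{OA} OpenAI, \emph{The Hilbert--Smith conjecture in every finite
dimension}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{CPP} H. Salzmann, D. Betten, T. Grundh\"ofer, H. H\"ahl, R. L\"owen and
M. Stroppel, \emph{Compact Projective Planes}, de Gruyter, 1995.

\bibitem{Se} J.-P. Serre, \emph{Groupes d'homotopie et classes de groupes
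ab\'eliens}, Ann. of Math. (2) \textbf{58} (1953), 258--294.

\bibitem{Si} E. Siebert, \emph{Contractive automorphisms on locally compact
groups}, Math. Z. \textbf{191} (1986), 73--90.

\bibitem{Sp} E. H. Spanier, \emph{Algebraic Topology}, McGraw-Hill, 1966.

\bibitem{Th} P. Thurston, \emph{$4$-dimensional Busemann $G$-spaces are
$4$-manifolds}, Differential Geom. Appl. \textbf{6} (1996), 245--270.

\end{thebibliography}

\end{document}
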